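\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\gs}{\gtrsim}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Val}{Val}
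\DeclareMathOperator{\Cost}{Cost}

\begin{document}
\title[Ultrametricity and upper tails]{Ultrametricity and the upper tail problem for all hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to constant factors in the exponent, the upper tail of the number of edges induced by a $p$-random vertex set in an arbitrary weighted hypergraph of bounded rank. Equivalently, we treat every bounded-degree polynomial with nonnegative coefficients in independent Bernoulli$(p)$ variables. The rate is given by a deterministic variational problem, up to a factor $1\pm\eps$ in the threshold and an additive error $O(\log^3(1/p))$. Nothing is assumed about codegrees, symmetry or sparsity. The variational problem combines a planted set with a hierarchy of nested couplings, and its value can be of smaller order than both the mean-field and the Poisson predictions. The hierarchy comes from an ultrametric inequality, which holds under the measure biased by a high power of the polynomial.
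\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Fix an integer $d\ge1$, a finite set $V$, and weights $a_e\ge0$ on the subsets $e\subseteq V$, with $a_e=0$ when $|e|>d$. Let $\bX\subseteq V$ contain each vertex independently with probability $p\in(0,1/2]$, and put
\[
f(X)=\sum_{e\subseteq X}a_e,\qquad \ell=\log(1/p),\qquad R(T)=-\log\P\big(f(\bX)\ge T\big).
\]
Counts of sub-hypergraphs in Erd\H{o}s--R\'enyi hypergraphs, and counts of arithmetic patterns in random sets, are all of this form. Estimating $R(T)$ is the ``infamous upper tail'' problem of Janson and Ruci\'nski \cite{JR02}.

The high-moment method of Janson, Oleszkiewicz and Ruci\'nski \cite{JOR,JR11} determines $R$ to within a factor $\ell$ for every $f$ (see Lemma~\ref{lem:plant}). That factor has since been removed for many special families, each time using the structure of the family. Here we remove it for all $f$.

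\begin{defn}\label{def:Phi}
A \emph{face} is a nonempty subset of $V$ of size at most $d$. Let $\kappa=10^{-d}$. A \emph{strategy} $(S,J)$ consists of a \emph{planted set} $S\subseteq V$ and a \emph{coupling} $J_I\in[0,\kappa\ell]$ for each face $I\subseteq V\setminus S$. Its \emph{weights} are $w_\emptyset=1$ and, recursively,
\begin{equation}\label{eq:w}
w_I=\ee^{J_I}\,\widehat w_I,\qquad
\widehat w_I=\begin{cases}p&|I|=1,\\ \max\{w_Aw_B:\ I=A\sqcup B,\ A,B\neq\emptyset\}&|I|\ge2.\end{cases}
\end{equation}
We set
\[
\val(S,J)=\sum_e a_e\,w_{e\setminus S},\qquad \cost(S,J)=|S|\,\ell+\sum_I w_IJ_I,
\]
and
\begin{equation}\label{eq:Phi}
\Phi(T)=\min\{\cost(S,J):\ \val(S,J)\ge T\},\qquad \min\emptyset=\infty .
\end{equation}
\end{defn}

One should read $w_I$ as the probability that $I$ is present under a tilted law. A face gets the product of the weights of its best two parts for free, and pays a relative entropy for any further boost.

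\begin{thm}\label{thm:main}
For every $d\ge1$ and $\eps\in(0,1)$ there is $C=C(d,\eps)$ such that, for every $f$ as above, every $p\in(0,1/2]$ and every $T>0$,
\begin{align}
\Phi\big((1-\eps)T\big)&\le C\big(R(T)+\ell^3\big),\label{eq:UB}\\
R(T)&\le C\big(\Phi((1+\eps)T)+\ell^2\big).\label{eq:LB}
\end{align}
\end{thm}

\begin{remark}
The constant does not depend on $V$, on the weights or on $p$. The additive terms can be dropped as soon as $\Phi((1-\eps)T)$ exceeds a large multiple of $\ell^3$. They cannot be dropped altogether: for $f(X)=p^{-1}\one_{v\in X}$ one has $\Phi(1)=0$ and $R(1/2)=\ell$.
\end{remark}

Under a symmetry assumption the shift in the threshold disappears.

\begin{cor}\label{cor:trans}
Suppose that the weights $a_e$ are invariant under a transitive group of permutations of $V$. If $\delta>0$, $T>0$ and $(1+\delta)\E f\le T\le f(V)$, then
\[
R(T)+\ell^3\asymp_{d,\delta}\Phi(T)+\ell^3 .
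\]
\end{cor}

This covers translation-invariant patterns in finite groups, and both copies and homomorphisms of a fixed $r$-uniform hypergraph $H$ in the Erd\H{o}s--R\'enyi hypergraph $\mathbf G^{(r)}_{n,p}$. Write $m(H)$ for the largest ratio of edges to vertices among sub-hypergraphs of $H$, so that $n^{-1/m(H)}$ is the threshold for the appearance of $H$.

\begin{cor}\label{cor:H}
Fix $\delta>0$ and an $r$-uniform hypergraph $H$ with $d\ge1$ edges, and let $f$ count copies of $H$ in $\mathbf G^{(r)}_{n,p}$. If $n^{-1/m(H)}\log^3n\ll p\le\min\{1/2,(1+\delta)^{-1/d}\}$, then
\[
R\big((1+\delta)\E f\big)\asymp_{H,\delta}\Phi\big((1+\delta)\E f\big).
\]
\end{cor}

\subsection{Beyond the mean-field approximation}

The three familiar mechanisms for upper deviations are special strategies. Taking $J=0$ is planting. Allowing couplings on single vertices gives product measures, as in the na\"ive mean-field approximation. Allowing couplings only on whole edges gives Poisson behavior.

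Definition~\ref{def:Phi} lets these mechanisms be stacked. For $d=2$ the cost is
\[
|S|\,\ell+\sum_v w_v\log\frac{w_v}{p}+\sum_{\{u,v\}}w_{uv}\log\frac{w_{uv}}{w_uw_v},
\]
a sparse form of the Bethe free energy. Stacking is necessary. Already for a forest of stars, the rate can be of smaller order than both the mean-field and the Poisson predictions (Proposition~\ref{prop:stars}).

Less obvious is that nothing more is needed. By \eqref{eq:w}, a given edge only profits from a family of couplings in which any two faces are nested or disjoint. The reason is an instability. Suppose that two strongly coupled faces overlap in a set $K$. Then the value near $K$ grows faster than linearly in the effort spent there, so the effort concentrates, until the vertices involved are important enough to be planted. Theorem~\ref{thm:ultra} makes this precise: on the vertices that are not worth planting, codegrees satisfy an ultrametric inequality.

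\subsection{Previous works}

General upper tail inequalities for polynomials were developed by Kim and Vu \cite{KV,Vu} and by Janson and Ruci\'nski \cite{JR02,JR04}. The logarithmic gap left in \cite{JOR} was closed for triangles and cliques by Chatterjee \cite{Cha} and by DeMarco and Kahn \cite{DK}. The latter conjectured that for subgraph counts the rate is always of planted or of Poisson type, which \v{S}ileikis and Warnke disproved \cite{SW}. The results closest to ours are those of Warnke \cite{W17,W20}. He closed the gap for a broad class of hypergraphs satisfying codegree conditions, including arithmetic progressions and other linear patterns.

A second line of work obtains sharp constants under stronger hypotheses. After the dense case was treated in \cite{CV}, nonlinear large deviations theory \cite{CD,Eld,Aug,CoDe} justified the mean-field approximation for functions of low complexity. Cook, Dembo and Pham \cite{CDP} did so for homomorphism counts of any $H$ in $\mathbf G^{(r)}_{n,p}$ when $p\gg n^{-1/\Delta'(H)}$, for a degree-like parameter $\Delta'(H)$. The resulting variational problem is studied in \cite{LZ,CN}. Their paper was our starting point. It notes that for smaller $p$ an argument must use special properties of the event in question. Theorem~\ref{thm:main} shows that, up to constants, positivity and bounded degree are enough.

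Harel, Mousset and Samotij \cite{HMS} showed that planting is optimal for polynomials that satisfy an entropic stability condition. With \cite{BB}, this settles the localized regime for regular graphs. Recently Cohen Antonir, Harel, Mousset and Samotij \cite{CHMS} treated connected irregular graphs in a range of densities where the mean-field approximation can fail.

Two-sided estimates with constants depending only on the degree are known for Gaussian chaoses \cite{Lat}, where they are indexed by partitions, and for nonnegative chaoses in variables with regularly growing moments \cite{Mel}. Sparse Bernoulli variables are outside these classes. For lower tails in critical regimes, Kwan and Pham \cite{KP} found a formula that combines a mean-field cost with a Poisson cost.

We use several existing ideas. The passage to high moments is from \cite{JOR}, and our planted sets play the role of the cores of \cite{HMS}. The identity \eqref{eq:GNZ} is the discrete Georgii--Nguyen--Zessin formula \cite{NZ}. The expansion \eqref{eq:square} is a discrete form of the variance formula for innovations of point processes \cite{BMP}. The cost in Definition~\ref{def:Phi} is in the spirit of Kikuchi's cluster variation method \cite{Kik}.

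\subsection{Discussion}

Theorem~\ref{thm:main} does not identify the leading constant, so it does not contain the sharp asymptotics of \cite{CDP,HMS,CHMS} in the ranges where those apply. It does not determine rates smaller than $\ell^3$, and we do not claim that the exponent $3$ is optimal. Like a mean-field reduction, it replaces a probability by a deterministic optimization problem, here with one real variable per face, which still has to be evaluated in each example. Positivity of the coefficients is used throughout.

\subsection{Organization}

In \S\ref{sec:tools} we state the two main technical results, an ultrametricity lemma and a realization lemma. They are proved in \S\ref{sec:ultra} and \S\ref{sec:real}. We deduce \eqref{eq:UB} in \S\ref{sec:UB} and \eqref{eq:LB} in \S\ref{sec:LB}. The corollaries and the star forest are treated in \S\ref{sec:apps}.

\subsection{Notational conventions}

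Implied constants in $\ls,\gs,\asymp$ depend only on $d$ and on the fixed parameters ($\eps,\delta,M,H$) of the statement at hand. The law of $\bX$ is $\mu$. We write $X+v$ and $X-v$ for adding and removing a vertex, and $Kyz$ for $K\cup\{y,z\}$. Two sets \emph{cross} if they intersect and neither contains the other. A family without crossing pairs is \emph{laminar}. Finally,
\[
\E_Sf=\sum_ea_ep^{|e\setminus S|},\qquad
a^S_A=\sum_{e:\,e\setminus S=A}a_e,\qquad
\partial_If(X)=\sum_{e\supseteq I,\ e\setminus I\subseteq X}a_e .
\]
Thus $\E_Sf$ is the mean of $f(\bX)$ given $S\subseteq\bX$.

\section{Hierarchies, ultrametricity and realization}\label{sec:tools}

\subsection{Planting and hierarchies}

The first lemma is standard \cite{JOR,HMS}.

\begin{lem}\label{lem:plant}
\textup{(a)} For $S\subseteq V$ and $\eps\in(0,1)$ we have $\P(f(\bX)\ge(1-\eps)\E_Sf)\ge\eps p^{|S|+d}$.

\textup{(b)} For every integer $Q\ge1$ we have $\E f^Q\le(\max_{|S|\le dQ}\E_Sf)^Q$.
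\end{lem}

\begin{proof}
For (a), condition on $S\subseteq\bX$ and use $f\le f(V)\le p^{-d}\E_Sf$. For (b), write $\E f^Q=\sum a_{e_1}\cdots a_{e_Q}p^{|e_1\cup\dots\cup e_Q|}$ and sum over $e_Q,e_{Q-1},\dots$ in turn.
\end{proof}

A \emph{hierarchy} on a nonempty set $I$ is a maximal laminar family of nonempty subsets of $I$. It has $2|I|-1$ members, including $I$ and all singletons. Each member that is not a singleton is the disjoint union of two members, its \emph{children}. Unwinding \eqref{eq:w} gives
\begin{equation}\label{eq:hier}
w_I=p^{|I|}\exp\Big(\max_{\cT}\sum_{B\in\cT}J_B\Big),
\end{equation}
where $\cT$ ranges over hierarchies on $I$. Also, $\widehat w_I\ge\prod_Bw_B$ for every partition of $I$ into at least two parts $B$. These facts, and the next lemma, hold for any nonnegative couplings.

\begin{lem}[Amplification]\label{lem:amp}
Let $J$ vanish outside a family $\cS$ of faces, let $M\ge1$, and let $w^+$ be the weights of $J^+=J+(\log M)\one_{\cS}$. Then $w\le w^+\le M^{2d}w$, and $w^+_A\ge Mw_A$ for every face $A$ that contains a member of $\cS$.
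\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:hier}. So does the second, if an optimal hierarchy for $w_A$ has a member in $\cS$. Otherwise $w_A=p^{|A|}$, and we may use any hierarchy on $A$ with a member in $\cS$.
\end{proof}

\subsection{The ultrametricity lemma}

Let $f\not\equiv0$ and let $Q\ge1$ be an integer. Define the biased measure $\nu$ and, when $f(X)>0$, the \emph{load} of a nonempty set $I$ by
\begin{equation}\label{eq:nu}
\nu(X)=\frac{\mu(X)f(X)^Q}{\E f^Q},\qquad b_I(X)=\frac{Q\,\partial_If(X)}{f(X)} .
\end{equation}
If $I\subseteq X$, then $b_I(X)/Q$ is the probability that an edge $e\subseteq X$, chosen proportionally to $a_e$, contains $I$. So on subsets of $X$ the load is decreasing, and
\begin{equation}\label{eq:sums}
\sum_{z\in X\setminus I}b_{Iz}\le d\,b_I,\qquad \sum_{v\in X}b_v\le dQ,\qquad \sum_{\emptyset\ne I\subseteq X}b_I\le2^dQ .
\end{equation}

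Given $\lambda\ge1$ and $\Theta\ge2$, a \emph{defect} of $X$ is a triple $(K,y,z)$, with $\emptyset\ne K\subseteq X$ and $y,z$ distinct in $X\setminus K$, such that
\[
\max\{b_K,b_y,b_z\}\le\lambda/2\qquad\text{and}\qquad\min\{b_{Ky},b_{Kz}\}\ge\Theta(1+b_{Kyz}).
\]

\begin{thm}[Ultrametricity lemma]\label{thm:ultra}
If $Q\ge1000\lambda^3$ and $p\ee^{4\lambda}\le1/2$, then
\[
\sum_X\nu(X)\sum_{\textup{defects of }X}b_{Kyz}(X)\le\frac{C(d)\,Q}{\Theta}.
\]
\end{thm}

Thus a typical edge contains no defect when $\Theta$ is large. Taking $K$ to be a single vertex, we see that $1/(1+b_{yz})$ is then an ultrametric, up to a factor $2\Theta$, on the vertices of the edge with load at most $\lambda/2$.

\subsection{The realization lemma}

\begin{defn}
A \emph{tree system of order $r$ and height $L$} consists of the following.
\begin{itemize}
\item Disjoint sets $V_1,\dots,V_r\subseteq V$ and a hierarchy $\cT$ on $[r]$. Write $V_B=\prod_{k\in B}V_k$.
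\item Coefficients $a:V_{[r]}\to[0,\infty)$.
\item For each $B\in\cT$, functions $w_B:V_B\to[0,\infty)$ and $J_B:V_B\to[0,L]$. If $|B|=1$ we require $w_B\le p\ee^{J_B}$. If $B$ has children $B',B''$ we require
\begin{equation}\label{eq:tree}
w_B(t)\le\ee^{J_B(t)}\,w_{B'}(t|_{B'})\,w_{B''}(t|_{B''}).
\end{equation}
\end{itemize}
Its \emph{value} is $\sum_ta(t)w_{[r]}(t)$ and its \emph{cost} is $\sum_{B}\sum_tw_B(t)J_B(t)$. Its \emph{polynomial} $F(X)$ is the sum of $a(t)$ over the tuples $t$ with all entries in $X$.
\end{defn}

\begin{thm}[Realization lemma]\label{thm:real}
Let $1\le L\le2\cdot10^{-r}\ell$, $q\ge\ell^2$ and $T>0$. If a tree system of order $r$ and height $L$ has cost at most $q$ and value at least $T$, then
\[
\P\big(F(\bX)\ge12^{-r}T\big)\ge\ee^{-C(r)q}.
\]
\end{thm}

\section{Proof of Theorem \ref{thm:ultra} (ultrametricity lemma)}\label{sec:ultra}

The inequality comes from expanding a square. Let $\psi(t)=\min\{t,\sqrt t\}$. Let $\chi$ equal $1$ on $[0,\lambda]$, equal $0$ on $[2\lambda,\infty)$, and be linear in between. Fix a face $K$. For $Y\supseteq K$ and $y\in Y\setminus K$ put
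\[
\alpha_y(Y)=\psi(b_{Ky}(Y))\,\chi(b_y(Y))\,\chi(b_K(Y)),
\]
with $\alpha_y(Y)=0$ if $f(Y)=0$. If $\alpha_y(Y)\ne0$, then $b_y(Y)\le2\lambda$. In that case $f(Y-y)>0$ and
\begin{equation}\label{eq:ratio}
\frac{\nu(Y)}{\nu(Y-y)}=\frac p{1-p}\Big(1-\frac{b_y(Y)}Q\Big)^{-Q}\le2p\ee^{3\lambda}\le1 .
\end{equation}
For $X\supseteq K$ with $f(X)>0$ let
\[
D(X)=\sum_{y\in X\setminus K}\alpha_y(X)-\sum_{y\notin X}\frac{\nu(X+y)}{\nu(X)}\,\alpha_y(X+y).
\]
Expand $\sum_{X\supseteq K}\nu(X)D(X)^2\ge0$, and assign the term indexed by $(X,y,z)$ to $Y=X\cup\{y,z\}$. The terms with $y=z$ contribute $\nu(Y)\alpha_y(Y)^2(1+\nu(Y)/\nu(Y-y))$, which we bound using \eqref{eq:ratio}. For $y\ne z$ there are four possible sets $X$. Abbreviate
\[
\alpha_y=\alpha_y(Y),\quad \alpha_z=\alpha_z(Y),\quad \alpha_y'=\alpha_y(Y-z),\quad \alpha_z'=\alpha_z(Y-y),\quad f_0=f(Y-y-z),
\]
and
\[
\rho=\frac{\nu(Y-y)\nu(Y-z)}{\nu(Y)\nu(Y-y-z)}=\Big(\frac{f(Y-y)f(Y-z)}{f(Y)f_0}\Big)^Q .
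\]
(If $f_0=0$, then $\alpha'_y=\alpha'_z=0$ and we set $\rho=0$.) The four terms add up to $\nu(Y)$ times $\alpha_y\alpha_z-\alpha_y'\alpha_z-\alpha_y\alpha_z'+\rho\alpha_y'\alpha_z'$. Therefore
\begin{equation}\label{eq:square}
0\le\sum_{Y\supseteq K}\nu(Y)\Big[2\sum_y\alpha_y^2+\sum_{y\ne z}N_{yz}\Big],\qquad
N_{yz}=(\alpha_y-\alpha_y')(\alpha_z-\alpha_z')-(1-\rho)\alpha_y'\alpha_z' ,
\end{equation}
where $y,z$ range over $Y\setminus K$.

From now on $Y$ is fixed, $f(Y)>0$, and loads without an argument are evaluated at $Y$. We will show that the bracket in \eqref{eq:square} is at most
\begin{equation}\label{eq:bracket}
C(d)\,b_K-\frac\Theta4\sum_{y,z:\ (K,y,z)\text{ a defect}}b_{Kyz}.
\end{equation}
Summing over $K$ and using \eqref{eq:sums} then proves the theorem. The diagonal part is at most $2\sum_yb_{Ky}\le2d\,b_K$. We split the other terms into two cases.

\subsection*{Case A: $\max\{b_y,b_z\}>12\lambda$}

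Say $b_y>12\lambda$. Then $\alpha_y=0$, so $N_{yz}=-\alpha'_y\alpha_z+\rho\alpha_y'\alpha_z'\le\rho\alpha_y'\alpha_z'$. We may thus assume that $\alpha_y'\alpha_z'\ne0$, so that $b_y(Y-z)$ and $b_z(Y-y)$ are at most $2\lambda$. Hence $f(Y-z)$ and $f(Y-y)$ are at most $f_0/(1-2\lambda/Q)$. Since $f_0\le(1-b_y/Q)f(Y)$, we get
\[
\rho\,\frac{f(Y)}{f_0}\le\ee^{6\lambda}\Big(\frac{f_0}{f(Y)}\Big)^{Q-1}\le\ee^{6\lambda-b_y/2}\le1 .
\]
Also $(\alpha_y')^2\le b_{Ky}(Y-z)\le b_{Ky}f(Y)/f_0$, and likewise for $z$. So $N_{yz}\le(b_{Ky}+b_{Kz})/2$.

Next, $b_y-b_{yz}\le b_y(Y-z)\le2\lambda$, and similarly $b_z-b_{yz}\le2\lambda$. This forces $b_{yz}\ge10\lambda$, and then $b_{yz}\ge\frac12\max\{b_y,b_z\}$. By \eqref{eq:sums}, each vertex has at most $2d$ such partners. So Case A contributes at most $2d\sum_yb_{Ky}\le2d^2b_K$.

\subsection*{Case B: $b_y,b_z\le12\lambda$}

Write $\sigma_I=b_I/Q$. For nonempty $I\subseteq Y-z$ we have $b_I(Y-z)=(b_I-b_{Iz})/(1-\sigma_z)$, and $\sigma_z\le1/2$. Hence
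\begin{equation}\label{eq:move}
b_I-b_{Iz}\le b_I(Y-z)\le2b_I,\qquad|b_I(Y-z)-b_I|\le2(b_{Iz}+\sigma_zb_I).
\end{equation}
If $b_K>14\lambda$ or $b_{Ky}=0$, then $\alpha_y=\alpha_y'=0$ and $N_{yz}=0$. So we assume that $b_K\le14\lambda$ and $b_{Ky},b_{Kz}>0$. Put $\psi_y=\psi(b_{Ky})$.

Since $\psi$ is concave and increasing with $\psi(0)=0$, we have $|\psi(s)-\psi(t)|\le|s-t|\psi(t)/t$ for $s\ge0$, $t>0$. The function $\chi$ is $\lambda^{-1}$-Lipschitz. So \eqref{eq:move} gives $\alpha_y'\le2\psi_y$ and
\[
|\alpha_y-\alpha_y'|\le54\,\psi_y\Delta_{yz},\qquad
\Delta_{yz}=\frac{b_{Kyz}}{b_{Ky}}+\frac{b_{yz}+b_{Kz}}\lambda+\sigma_z .
\]
By \eqref{eq:sums}, $\sum_z\Delta_{yz}\le28d$. Using $uv\le(u^2+v^2)/2$ and the symmetry in $y$ and $z$, the first parts of the $N_{yz}$ add up to at most
\[
\sum_{y,z}54^2\psi_y^2\Delta_{yz}^2\ls\sum_yb_{Ky}\ls b_K .
\]

For the second parts, note that $f_0/f(Y)=1-\sigma_y-\sigma_z+\sigma_{yz}\in[1/2,1]$. Thus
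\[
\rho=\Big(1+\frac{\sigma_y\sigma_z-\sigma_{yz}}{f_0/f(Y)}\Big)^Q\le\exp\Big(\frac{288\lambda^2}Q-b_{yz}\Big)\le\ee^{-b_{Kyz}}+\frac1\lambda ,
\]
where we used $Q\ge1000\lambda^3$. It follows that
\[
-(1-\rho)\alpha_y'\alpha_z'\le\frac4\lambda\psi_y\psi_z-\frac12\min\{1,b_{Kyz}\}\,\alpha_y'\alpha_z' .
\]
The first term on the right sums to at most $4(db_K)^2/\lambda\le56d^2b_K$. The second term is never positive.

Suppose finally that $(K,y,z)$ is a defect. Then we are in Case B, and by \eqref{eq:move} all the cutoffs in $\alpha_y'$ and $\alpha_z'$ equal $1$. Moreover $b_{Ky}(Y-z)\ge b_{Ky}-b_{Kyz}\ge\frac\Theta2(1+b_{Kyz})\ge1$, and likewise for $z$. So $\alpha_y'\alpha_z'\ge\frac\Theta2(1+b_{Kyz})$, and the second term is at most $-\Theta b_{Kyz}/4$. This proves \eqref{eq:bracket}. \qed

\section{Proof of Theorem \ref{thm:real} (realization lemma)}\label{sec:real}

We reveal one class $V_k$ at a time. With probability $\ee^{-O(q)}$, what remains is a tree system of smaller order with comparable cost and value. We identify a set $x$ with its indicator vector $(x_i)$.

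\begin{lem}\label{lem:change}
Let $1\le L\le\ell/5$, $q\ge\ell^2$ and $T>0$. Let $\U$ be the law of a random set $x\subseteq V_1$ with independent inclusion probabilities $u_i\in[p,p\ee^L]$, where $\sum_iu_i\log(u_i/p)\le q$. Call a nonzero function $\varphi\ge0$ \emph{local} if $\max\varphi\le p^{-2}\E_\U\varphi$ and, for some set $G$, it depends only on $x\cap G$ and vanishes when $|x\cap G|>6L$.

Let $Y$ be a nonnegative linear combination of local functions with $\E_\U Y\ge T/3$, and let $Z\ge0$ satisfy $\E_\U Z\le28q$. Then with probability at least $\ee^{-9q}$ the set $x=\bX\cap V_1$ satisfies
\begin{equation}\label{eq:good}
Y(x)\ge T/12\qquad\text{and}\qquad Z(x)\le336\,q\,Y(x)/T .
\end{equation}
\end{lem}

\begin{proof}
Let $\Q$ have density $Y/\E_\U Y\le p^{-2}$ with respect to $\U$. The first condition in \eqref{eq:good} fails with $\Q$-probability at most $(T/12)/\E_\U Y\le1/4$. The second fails with $\Q$-probability at most $\E_\U[TZ/(336q)]/\E_\U Y\le1/4$.

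Put $W(x)=\sum_{i\in x}\log(u_i/p)$. The measure $\Q$ is a mixture of the laws with densities $\varphi/\E_\U\varphi$ for local $\varphi$. Under each of these, the coordinates outside $G$ have their $\U$-law, and at most $6L$ points of $G$ are present. So $\E_\Q W\le q+6L^2\le2q$. Hence, with $\Q$-probability at least $1/4$, both \eqref{eq:good} and $W\le8q$ hold. On this event, the density of $\Q$ with respect to the law of $\bX\cap V_1$ is at most $p^{-2}\ee^{W}\le p^{-2}\ee^{8q}$. Finally, $p^2/4\ge\ee^{-q}$ because $\ell\ge5$.
\end{proof}

We prove the theorem by induction on $r$. If $r\ge2$, then $\cT$ has a member of size two, and after relabeling we may assume that it is $\{1,2\}$. For $i\in V_1$ let $u_i=\max\{w_{\{1\}}(i),p\}$. These satisfy the hypotheses of Lemma~\ref{lem:change}. All expectations below are under the corresponding law $\U$.

If $r=1$, apply Lemma~\ref{lem:change} with $Z=0$ and $Y(x)=\sum_ia(i)w_{\{1\}}(i)x_i/u_i\le F(x)$.

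Now let $r\ge2$, so that $1\le L\le\ell/50$. For $i\in V_1$ and $j\in V_2$, abbreviate $w_j=w_{\{2\}}(j)$, $J_j=J_{\{2\}}(j)$, $\omega_{ij}=w_{\{1,2\}}(i,j)$ and $J_{ij}=J_{\{1,2\}}(i,j)$. By \eqref{eq:tree}, we may discard every $j$ with $w_j=0$.

\subsection*{Step 1: selecting $j$ by likelihood ratios}

Let $\theta_{ij}=\omega_{ij}/w_j\le\ee^{J_{ij}}u_i<1$. Call $i$ a \emph{neighbor} of $j$ if $\theta_{ij}>\ee u_i$, in which case $J_{ij}>1$. Put
\[
E_j=\sum_{i\text{ a neighbor of }j}\theta_{ij}J_{ij},\qquad\text{so that}\qquad\sum_jw_jE_j\le\sum_{i,j}\omega_{ij}J_{ij}.
\]
We construct functions $\widetilde w_j(x)$ and $\varphi_{ij}(x)$ such that each $\varphi_{ij}$ is local or identically zero, and
\begin{gather}
w_j\le\widetilde w_j\le\ee^{9L}w_j,\qquad0\le\varphi_{ij}\le x_i\widetilde w_j,\qquad\omega_{ij}/3\le\E\varphi_{ij}\le\omega_{ij},\label{eq:phi}\\
\E\big[\widetilde w_j\widetilde J_j\big]\le2w_jJ_j+28w_jE_j,\qquad\text{where }\widetilde J_j=J_j+\log(\widetilde w_j/w_j).\label{eq:newcost}
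\end{gather}

If $E_j>\ee^{2L}$, take $\widetilde w_j=\ee^Lw_j$ and $\varphi_{ij}=x_i\omega_{ij}/u_i$. Then \eqref{eq:phi} is clear, and $\widetilde w_j\widetilde J_j\le2L\ee^Lw_j\le2w_jE_j$.

Suppose that $E_j\le\ee^{2L}$. Each term of $E_j$ is at most $L$. So we can greedily split the neighbors of $j$ into $m\le1+E_j/L$ groups $G$, each contributing at most $2L$ to $E_j$. For each group let
\[
\Lambda_G=\prod_{i\in G}\Big(\frac{\theta_{ij}}{u_i}\Big)^{x_i}\Big(\frac{1-\theta_{ij}}{1-u_i}\Big)^{1-x_i},\qquad
H_G=\sum_{i\in G}J_{ij}x_i,\qquad
\Lambda'_G=\Lambda_G\one_{1\le H_G\le6L}.
\]
Here $\Lambda_G\le\ee^{H_G}$ is the likelihood ratio that changes $u_i$ to $\theta_{ij}$ on $G$. Put $\xi=\sum_G\Lambda'_G$ and
\[
\widetilde w_j=(1+\xi)w_j,\qquad
\varphi_{ij}=\begin{cases}x_iw_j\Lambda'_G&\text{if }i\in G,\\ x_i\omega_{ij}/(\ee u_i)&\text{if $i$ is not a neighbor of $j$.}\end{cases}
\]
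Then $1+\xi\le1+(1+\ee^{2L})\ee^{6L}\le\ee^{9L}$. Let $i\in G$. Under the law tilted by $\Lambda_G$ and conditioned on $x_i=1$, the variable $H_G$ is at least $1$ and has mean at most $3L$. By Markov's inequality, $\E\varphi_{ij}\in[\omega_{ij}/2,\omega_{ij}]$. Also $\max\varphi_{ij}/\E\varphi_{ij}\le2\ee^{6L}/p\le p^{-2}$ and $|x\cap G|\le H_G$, so $\varphi_{ij}$ is local. The remaining cases of \eqref{eq:phi} are immediate.

For \eqref{eq:newcost}, we have $\E(1+\xi)\le2+E_j/L$ and $J_j\le L$, so $J_j\E(1+\xi)\le2J_j+E_j$. It remains to check that $\E[(1+\xi)\log(1+\xi)]\le27E_j$.
\begin{itemize}
\item If $m=0$, then $\xi=0$.
\item If $m=1$, then $\xi\le\Lambda_G\le\ee^{H_G}$, and $\xi\neq0$ only if $H_G\ge1$. This gives $(1+\xi)\log(1+\xi)\le4\Lambda_GH_G$, whose mean is $4E_j$.
\item If $m\ge2$, then $E_j\ge L$, and the mean is at most $9L(2+E_j/L)\le27E_j$.
\end{itemize}

\subsection*{Step 2: the reduced system}

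For $B\in\cT$ with $B\supseteq\{1,2\}$ and $t=(i,j,\dots)\in V_B$, put $\varphi_B(t)=w_B(t)\varphi_{ij}/\omega_{ij}$. If $\omega_{ij}=0$, then $w_B(t)=0$ and we put $\varphi_B(t)=0$. For $B\supsetneq\{1,2\}$, the inequality \eqref{eq:tree} remains true when $w_B$ and the weight of the child containing $\{1,2\}$ are replaced by the corresponding functions $\varphi$.

Given $x$, we define a tree system on the index set $\{2,\dots,r\}$, with hierarchy $\{B-1:B\in\cT,\ B\ne\{1\}\}$ and coefficients $\widetilde a(t')=\sum_{i\in x}a(i,t')$.
\begin{itemize}
\item Members of $\cT$ disjoint from $\{1,2\}$ keep their weights and couplings.
\item The singleton $\{2\}$ gets $\widetilde w_j$ and $\widetilde J_j$.
\item For $B\supsetneq\{1,2\}$, let $\widetilde w_{B-1}(t')=\max_i\varphi_B(i,t')$ and $\widetilde J_{B-1}(t')=J_B(i^*,t')$, where $i^*$ attains the maximum.
\end{itemize}
By \eqref{eq:phi}, this is a tree system of height $10L$. When $\bX\cap V_1=x$, its polynomial takes the same value at $\bX$ as $F$. Since $\varphi_{ij}$ vanishes unless $i\in x$, its value is at least
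\[
Y(x)=\sum_ta(t)\varphi_{[r]}(t).
\]
The members containing the index $2$ contribute to its cost at most
\[
Z(x)=\sum_j\widetilde w_j\widetilde J_j+\sum_{B\supsetneq\{1,2\}}\sum_t\varphi_B(t)J_B(t).
\]
By \eqref{eq:phi} and \eqref{eq:newcost}, we have $\E Y\ge T/3$ and $\E Z\le28q$. So Lemma~\ref{lem:change} applies.

Fix $x$ satisfying \eqref{eq:good}, and multiply the weights of all members containing the index $2$ by $s=T/(12Y(x))\le1$. The defining inequalities are preserved, because exactly one child of such a member contains $2$. The new system has value at least $T/12$ and cost at most $q+sZ(x)\le29q$. Its height is $10L\le2\cdot10^{-(r-1)}\ell$. By induction and independence,
\[
\P\big(F(\bX)\ge12^{-r}T\big)\ge\ee^{-9q}\,\ee^{-29C(r-1)q}.
\]
This completes the induction. \qed

\section{Proof of Theorem \ref{thm:main} -- upper bound on the tail probability}\label{sec:UB}

We prove \eqref{eq:UB} with $1-5\eps$ in place of $1-\eps$, for $\eps<1/5$. We may assume that $R=R(T)$ is finite. Let $\ell_0=\ell_0(d,\eps)$ be a large constant.

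If $\ell\le\ell_0$, take $Q=\lceil(R+1)/\eps\rceil$. Since $\E f^Q\ge T^Q\ee^{-R}$, Lemma~\ref{lem:plant}(b) gives a set $S$ with $|S|\le dQ$ and $\E_Sf\ge(1-\eps)T$. The strategy $(S,0)$ has cost at most $dQ\ell_0\ls R+\ell^3$, as required.

From now on $\ell>\ell_0$. Put
\[
\lambda=\frac{\kappa\ell}2,\qquad L=\frac{\lambda}{2d(d+1)^d},\qquad Q=\Big\lceil\frac{R+\log(4/\eps)}\eps+1000\lambda^3\Big\rceil\ls R+\ell^3 .
\]
Let $\nu$ and $b_I$ be as in \eqref{eq:nu}. Then
\begin{equation}\label{eq:typ}
\nu\big(f<(1-\eps)T\big)\le(1-\eps)^Q\ee^R\le\eps/4 .
\end{equation}
Fix $\Theta=\Theta(d,\eps)\ge2$ so that the bound in Theorem~\ref{thm:ultra} is at most $\eps Q/4$, and put $\Gamma=2(4\Theta)^d$.

\subsection{Cavity weights}

The strategy will be read off from the effect of adding vertices to a well-chosen set. Let $f(X)>0$, and let $A$ be disjoint from $X$ with $|A|\le d$. Define
\[
h_A(X)=\sum_{\emptyset\ne I\subseteq A}b_I(X)=Q\,\frac{f(X\cup A)-f(X)}{f(X)},\qquad\pi_A(X)=p^{|A|}\ee^{h_A(X)} .
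\]
Then
\begin{equation}\label{eq:GNZ}
\frac{\nu(X\cup A)}{\nu(X)}=\Big(\frac p{1-p}\Big)^{|A|}\Big(1+\frac{h_A(X)}Q\Big)^Q\le(1+\eps)\,\pi_A(X).
\end{equation}
Call such a set $A$ \emph{open at $X$} if $h_A(X)\le\lambda$. Subsets of open sets are open. Call $A$ \emph{tame at $X$} if it is open and all crossing $I,I'\subseteq A$ satisfy
\begin{equation}\label{eq:tame}
\min\{b_I(X),b_{I'}(X)\}<\Gamma\Big(1+\max_{I\cup I'\subseteq B\subseteq A}b_B(X)\Big).
\end{equation}
The empty set is tame. Let $S(X)=\{v\in X:b_v(X)\ge L\}$ and
\[
\Val(X)=\sum_{A\text{ tame}}a_A^{S(X)}\pi_A(X),\qquad\Cost(X)=\sum_{I\ne\emptyset\text{ open}}\pi_I(X)\,b_I(X).
\]
The inequality \eqref{eq:UB} follows from the next two lemmas.

\begin{lem}\label{lem:cavity}
There is a set $X'$ with $f(X')>0$, $\Val(X')\ge(1-4\eps)T$ and $\Cost(X')\ls Q$.
\end{lem}

\begin{lem}\label{lem:nest}
If $f(X)>0$, then some strategy has value at least $\ee^{-\eps}\Val(X)$ and cost $\ls Q+\Cost(X)$.
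\end{lem}

\subsection{Proof of Lemma \ref{lem:cavity}}

Sample $X$ from $\nu$, and then an edge $e\subseteq X$ with probability $a_e/f(X)$. Let $t_k=(d+1)^kL$. Take the least $k\in\{0,\dots,d\}$ such that no $v\in e$ has $b_v(X)\in[t_k,t_{k+1})$, and put
\[
A=\{v\in e:b_v(X)<t_k\},\qquad X'=X\setminus A .
\]
We show that $X'$ has the required properties with positive probability.

\smallskip\noindent\emph{Step 1: $A$ is open at $X'$ and equals $e\setminus S(X')$.} We have
\begin{equation}\label{eq:loss}
f(X)-f(X')\le\sum_{v\in A}\partial_vf(X)\le\frac{dt_k}Qf(X)\le\frac{\lambda}{2Q}f(X).
\end{equation}
Hence $f(X')>0$ and $h_A(X')\le\lambda$. If $v\in e\setminus A$, then
\[
\partial_vf(X')\ge\partial_vf(X)-\big(f(X)-f(X')\big)\ge(t_{k+1}-dt_k)f(X)/Q\ge Lf(X')/Q,
\]
so $v\in S(X')$. Since $A$ is disjoint from $X'$, the claim follows.

\smallskip\noindent\emph{Step 2: $A$ is usually tame.} Say that $e$ is \emph{defective} if $Kyz\subseteq e$ for some defect $(K,y,z)$ of $X$. By Theorem~\ref{thm:ultra}, this has probability at most $\eps/4$. Suppose that $e$ is not defective, and write $b_I=b_I(X)$. All nonempty subsets of $A$ have load at most $\lambda/2$. Therefore
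\[
1+\min\{b_{Ky},b_{Kz}\}\le2\Theta(1+b_{Kyz})
\]
for all nonempty $K\subseteq A$ and distinct $y,z\in A\setminus K$. By induction on $|U|$, every nonempty $U\subseteq A\setminus K$ satisfies
\[
1+\min_{v\in U}b_{Kv}\le(2\Theta)^{|U|-1}(1+b_{K\cup U}).
\]
Indeed, for $|U|\ge2$ pick distinct $y,z\in U$, apply the previous inequality to $(K\cup U)\setminus\{y,z\}$, and use the induction hypothesis for $U-y$ and $U-z$.

Let $I,I'\subseteq A$ cross. Take $K=I\cap I'$ and $U=(I\cup I')\setminus K$. Each $Kv$ with $v\in U$ lies in $I$ or in $I'$, so
\[
1+\min\{b_I,b_{I'}\}\le(2\Theta)^d(1+b_{I\cup I'}).
\]
For nonempty $I\subseteq A$ we have $b_I=\frac{f(X')}{f(X)}\sum_{I\subseteq B\subseteq A}b_B(X')$, and $f(X')/f(X)\in[1/2,1]$. Thus \eqref{eq:tame} holds at $X'$.

\smallskip\noindent\emph{Step 3: the value.} By Step 1, the pair $(X',e)$ determines $A$ and $X$. So by Step 2 and \eqref{eq:GNZ}, every $X_0$ with $f(X_0)>0$ satisfies
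\[
\P(X'=X_0,\ e\text{ not defective})\le\sum_{A\text{ tame at }X_0}\frac{\nu(X_0\cup A)\,a_A^{S(X_0)}}{f(X_0\cup A)}\le(1+\eps)\,\nu(X_0)\frac{\Val(X_0)}{f(X_0)} .
\]
Summing over $X_0$ gives
\begin{equation}\label{eq:val}
\P\big(e\text{ not defective},\ \Val(X')<(1-2\eps)f(X')\big)\le(1+\eps)(1-2\eps)\le1-\eps .
\end{equation}

\smallskip\noindent\emph{Step 4: the cost.} Let
\[
\cC(X)=\sum_{\text{faces }I:\ I\cap X=\emptyset}p^{|I|}\Big(1+\frac{h_I(X)}Q\Big)^{Q-1}b_I(X).
\]
By the equality in \eqref{eq:GNZ}, $\nu(X)$ times the summand is at most $\nu(X\cup I)\,b_I(X\cup I)$. So $\E_\nu\cC\le2^dQ$ by \eqref{eq:sums}. We claim that always
\begin{equation}\label{eq:mono}
\Cost(X')\le4\,\cC(X)+\lambda .
\end{equation}
Write a face that is open at $X'$ as $I_1\cup I_2$, with $I_1\subseteq A$ and $I_2$ disjoint from $X$. Then $I_2$ is open at $X'$, and $\pi_{I_1\cup I_2}(X')\le\pi_{I_2}(X')$ because $p\ee^\lambda\le1$. The faces with $I_2=\emptyset$ contribute at most $h_A(X')\le\lambda$ to $\Cost(X')$. For fixed $I_2\ne\emptyset$,
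\[
\sum_{I_1\subseteq A}b_{I_1\cup I_2}(X')=\frac{Q\,\partial_{I_2}f(X)}{f(X')}\le2b_{I_2}(X).
\]
Put $h=h_{I_2}(X')\le\lambda$. Derivatives of $f$ are increasing functions, so \eqref{eq:loss} gives $h_{I_2}(X)\ge(1-\lambda/Q)h$. Hence
\[
\Big(1+\frac{h_{I_2}(X)}Q\Big)^{Q-1}\ge\exp\Big(h-\frac{3\lambda^2}Q\Big)\ge\frac{\ee^h}2 .
\]
So the faces with this $I_2$ contribute at most four times the corresponding term of $\cC(X)$. This proves \eqref{eq:mono}.

\smallskip
Each of the three events $\{e\text{ is defective}\}$, $\{f(X)<(1-\eps)T\}$ and $\{\cC(X)>2^{d+2}Q/\eps\}$ has probability at most $\eps/4$; for the second this is \eqref{eq:typ}. So some outcome avoids all three, as well as the event in \eqref{eq:val}. For this outcome $\Cost(X')\ls Q$ by \eqref{eq:mono}. Since $\lambda/(2Q)\le\eps$, we also get $\Val(X')\ge(1-2\eps)(1-\eps)^2T\ge(1-4\eps)T$. \qed

\subsection{Proof of Lemma \ref{lem:nest}}

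We drop the argument $X$ and plant $S=S(X)$. By \eqref{eq:sums}, $|S|\ell\le dQ\ell/L\ls Q$. Put
\[
\eta=2^{-d}\eps,\qquad\Gamma'=2^{d+1}(1+\Gamma)^d,\qquad M=\exp\big(2^d(1+\Gamma)^d\big).
\]
Call a face $I$ \emph{strong} if it is open and $b_I\ge\eta$. We define weights on the faces of $V\setminus S$ by induction on size. With $\widehat w_I$ as in \eqref{eq:w}, let
\[
w_I=\begin{cases}\min\{\pi_I,\ \ee^{\Gamma'b_I}\widehat w_I\}&\text{if $I$ is strong},\\ \widehat w_I&\text{otherwise},\end{cases}\qquad J_I=\log(w_I/\widehat w_I).
\]
We have $\pi_{A\cup B}\ge\pi_A\pi_B$ for disjoint $A,B$, and $\pi_v\ge p$. So by induction $p^{|I|}\le\widehat w_I\le w_I\le\pi_I$ for open $I$. Consequently $0\le J_I\le\min\{\lambda,\Gamma'b_I\}$ for strong $I$, and $J_I=0$ otherwise.

Let $J^+$ be obtained by adding $\log M$ on the strong faces. As $\ell>\ell_0$, we have $J^+\le\lambda+\log M\le\kappa\ell$, so $(S,J^+)$ is a strategy. By Lemma~\ref{lem:amp},
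\[
\sum_Iw_I^+J_I^+\le M^{2d}\Big(\Gamma'+\frac{\log M}\eta\Big)\Cost(X).
\]
It remains to show that $w_A^+\ge\ee^{-\eps}\pi_A$ for every tame $A$. If $A$ contains no strong face, then $h_A\le2^d\eta=\eps$ and this is clear. Otherwise $w_A^+\ge Mw_A$ by Lemma~\ref{lem:amp}, so it suffices to prove that $w_A\ge\pi_A/M$.

Call a nonempty $B\subseteq A$ \emph{dominant} if $b_B\ge\Gamma(1+\max_{B\subsetneq B'\subseteq A}b_{B'})$, where the maximum is $0$ when $B=A$. Dominant sets are strong. By \eqref{eq:tame}, no two of them cross.

If a nonempty $I\subsetneq A$ is not dominant, then $1+b_I\le(1+\Gamma)(1+b_{I'})$ for some $I'$ with $I\subsetneq I'\subseteq A$. Starting from any nonempty $I\subseteq A$ and iterating, we reach one of two conclusions.
\begin{itemize}
\item There is a dominant $B\supseteq I$ with $b_I\le2(1+\Gamma)^db_B$. We \emph{assign} $I$ to one such $B$.
\item The iteration ends at $A$, which is not dominant. Then $b_I\le(1+\Gamma)^d$, and we leave $I$ unassigned.
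\end{itemize}
For $B\subseteq A$, let $H_B$ be the sum of $b_I$ over all $I$ assigned to dominant subsets of $B$. Then $H_B\le h_B$, and $H_A\ge h_A-\log M$.

We claim that $w_B\ge p^{|B|}\ee^{H_B}$ whenever $B$ is dominant or $B=A$. The maximal dominant proper subsets $B'$ of $B$ are disjoint, and together with singletons they partition $B$. So by induction $\widehat w_B\ge p^{|B|}\exp(\sum_{B'}H_{B'})$. If $B$ is not dominant, this is the claim. If $B$ is dominant, the sets assigned to $B$ itself have total load at most $\Gamma'b_B$. Then both $\ee^{\Gamma'b_B}\widehat w_B$ and $\pi_B$ are at least $p^{|B|}\ee^{H_B}$, and the claim follows. Taking $B=A$ gives $w_A\ge\pi_A/M$. \qed

\section{Proof of Theorem \ref{thm:main} -- lower bound on the tail probability}\label{sec:LB}

We prove a stronger statement, which is also used for Corollary~\ref{cor:trans}.

\begin{prop}\label{prop:dich}
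Let $\eps\in(0,1)$ and $M\ge1$, and suppose that some strategy has cost at most $q$ and value at least $T>0$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] there is $S'\subseteq V$ with $|S'|\ell\ls q$ and $\E_{S'}f\ge(1-\eps)T$;
\item[(ii)] $R(MT)\ls q+\ell^2$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(S,J)$ be the strategy and put $\eta=\eps/(4d)$. Set all couplings smaller than $\eta$ to zero. By \eqref{eq:hier}, the cost does not increase and the value remains at least $(1-\eps/2)T$. Let $\cS$ be the family of faces that still have $J_I>0$. Then $\sum_{I\in\cS}w_I\le q/\eta$. Let $\ell_1=\ell_1(d,\eps,M)$ be a large constant.

Suppose first that $\ell\le\ell_1$. Then $|\cS|\le q/(\eta p^d)\ls q$. Let $S'$ be the union of $S$ and all members of $\cS$, so that $|S'|\ell\ls q$. A face $A\subseteq V\setminus S$ disjoint from $S'$ has $w_A=p^{|A|}$. Any other face has $w_A\le p^{|A|}\ee^{2d\kappa\ell}\le p^{|A|-1}$. In both cases $w_A\le p^{|A\setminus S'|}$, so (i) holds.

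Now let $\ell>\ell_1$. If $\E_Sf\ge(1-\eps)T$, then (i) holds with $S'=S$. Otherwise, the faces $A$ that contain a member of $\cS$ satisfy $\sum a^S_Aw_A\ge\eps T/2$. Apply Lemma~\ref{lem:amp} with a constant $M'=M'(d,\eps,M)$, to be chosen below. The new couplings are at most $\kappa\ell+\log M'\le2\kappa\ell$, and
\[
\sum_Iw_I^+J_I^+\ls q,\qquad\sum_{A\ne\emptyset}a^S_Aw_A^+\ge M'\eps T/2 .
\]

For each face $A\subseteq V\setminus S$, fix an enumeration $v_1,\dots,v_{|A|}$ and a hierarchy attaining the maximum in \eqref{eq:hier} for $J^+$. This gives a hierarchy on $[|A|]$. The number of possible hierarchies is bounded in terms of $d$. So for some $r\le d$ and some hierarchy $\cT$ on $[r]$, the faces that give $\cT$ carry a fraction $c(d)>0$ of the last sum. Partition $V\setminus S$ uniformly at random into $V_1,\dots,V_r$, and \emph{keep} such a face if $v_k\in V_k$ for all $k$. For some partition, the kept faces carry a fraction $c(d)d^{-d}$ of the sum.

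Identify tuples with their sets of entries. Let $a(t)=a^S_t$ if $t$ is kept, and $a(t)=0$ otherwise. For $B\in\cT$ and $t\in V_B$ put
\[
J_B(t)=J^+_t,\qquad w_B(t)=p^{|B|}\exp\Big(\sum_{B'\in\cT,\ B'\subseteq B}J_{B'}(t|_{B'})\Big)\le w^+_t ,
\]
and note that equality holds for kept faces. This is a tree system of height $2\kappa\ell\in[1,2\cdot10^{-r}\ell]$ and cost $\ls q$. For a suitable choice of $M'$, its value is at least $12^dMT$. Its polynomial depends only on $\bX\setminus S$, and is at most $f(\bX)$ when $S\subseteq\bX$. The latter event has probability at least $\ee^{-q}$, so (ii) follows from Theorem~\ref{thm:real}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:LB}]
We may assume that $q=\Phi((1+\eps)T)$ is finite. Apply Proposition~\ref{prop:dich} with threshold $(1+\eps)T$, precision $\eps/4$ and $M=1$. In case (ii) we are done. In case (i), since $(1-\eps/4)^2(1+\eps)\ge1$, Lemma~\ref{lem:plant}(a) gives
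\[
R(T)\le(|S'|+d)\ell+\log(4/\eps)\ls q+\ell^2 .\qedhere
\]
\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Transitive hypergraphs}

\begin{proof}[Proof of Corollary \ref{cor:trans}]
Choose $\eps=\eps(\delta)\in(0,1/2)$ so that $\gamma=(1-\eps)^2-(1+\delta)^{-1}>0$, and let $q=\Phi((1-\eps)T)$. Then $q\le\Phi(T)$, and $q\ls R(T)+\ell^3$ by \eqref{eq:UB}. So it suffices to show that $R(T)$ and $\Phi(T)$ are both $\ls q+\ell^3$. Both are at most $|V|\ell$, so we may assume that $q\le c|V|\ell$ for a small constant $c=c(d,\delta)$. We will show that $R(2T)\ls q+\ell^3$. This bounds $R(T)$, and by \eqref{eq:UB} it also bounds $\Phi(T)$.

Apply Proposition~\ref{prop:dich} with threshold $(1-\eps)T$ and $M=4$. In case (ii) we are done. In case (i) we get a set $S$ with $|S|\ell\ls q$ and $G(S)\ge\gamma T$, where
\[
G(S)=\E_Sf-\E f=\sum_ea_ep^{|e|}\big(p^{-|e\cap S|}-1\big).
\]
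The function $G$ is invariant under the group and superadditive on disjoint sets. Let $|U|\le|V|/(2d)$, and let $\sigma$ be a uniformly random element of the group. Each edge avoids $\sigma U$ with probability at least $1/2$. So for some $\sigma$ we have $G(S\setminus\sigma U)\ge\gamma T/2$, and hence $G(S\cup\sigma U)\ge G(U)+\gamma T/2$.

Start from $U=\emptyset$ and repeat this step $\lceil8/\gamma\rceil$ times, which is possible if $c$ is small. We obtain a set $U$ with $|U|\ell\ls q$ and $\E_Uf\ge4T$. Lemma~\ref{lem:plant}(a) completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:H}]
Here $V=\binom{[n]}r$, on which the symmetric group acts transitively. By Corollary~\ref{cor:trans}, it suffices to show that $R((1+\delta)\E f)\gg\ell^3$. Put $\omega=n^{1/m(H)}p\gg\log^3n\gs\ell^3$.

Let $H'\subseteq H$ have $k\ge1$ edges and $v'$ vertices, none isolated, and let $H$ have $v$ vertices. The number of copies of $H$ that meet a set $S\subseteq V$ in a copy of $H'$ is $\ls|S|^kn^{v-v'}$. Also $n^{v'}p^k\ge\omega^k$. Hence
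\[
\frac{\E_Sf}{\E f}-1\ls\sum_{k=1}^d\Big(\frac{|S|}\omega\Big)^k .
\]
Take $Q=\lfloor c\omega\rfloor$ with $c=c(H,\delta)$ small. Lemma~\ref{lem:plant}(b) gives $\E f^Q\le((1+\delta/2)\E f)^Q$, and Markov's inequality gives $R((1+\delta)\E f)\gs\omega$.
\end{proof}

\subsection{Neither mean-field nor Poisson}

\begin{prop}\label{prop:stars}
Let $1/p$ be a large integer, and put $g=\log\ell$ and $\Lambda=g^g$. Let $f$ count the edges induced in a forest of $N$ stars with $1/p$ leaves each, where $T=Np\Lambda g\ge\ell^3$. Then
\[
R(T/2)\ls T\log g .
\]
In contrast, every product measure under which $f$ has mean at least $T/2$ has relative entropy $\gs Tg$ with respect to $\mu$. A Poisson variable with mean $\E f=Np$ has rate $\asymp Tg\log g$ at $T/2$.
\end{prop}

\begin{proof}
Plant nothing, put the coupling $\log\Lambda$ on each center, and put the coupling $\log g$ on each edge. This strategy has value $T$ and cost $Np\Lambda\log\Lambda+T\log g=2T\log g$. The first claim follows from \eqref{eq:LB}. The Poisson rate is $\asymp T\log(T/(Np))\asymp Tg\log g$.

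Now fix a product measure. Consider a star whose center has probability $u$ and whose leaves have total probability $s$. It contributes $us$ to the mean. With $\phi(x)=x\log x-x+1$, it contributes at least $\phi(s)+p\phi(u/p)$ to the relative entropy, by convexity. This is $\gs g\,us$ in each of the following cases:
\begin{itemize}
\item $s\ge\sqrt\ell$, since then $\phi(s)\gs sg$;
\item $2\le s<\sqrt\ell$ and $u\le1/\ell$, since then $\phi(s)\gs s\ge\ell us$;
\item $2\le s<\sqrt\ell$ and $u>1/\ell$, since then $p\phi(u/p)\gs u\ell\ge\sqrt\ell\,us$;
\item $s<2$ and $u\ge p\sqrt\Lambda$, since then $p\phi(u/p)\gs u\log\Lambda$.
\end{itemize}
The remaining stars contribute at most $2Np\sqrt\Lambda\le T/4$ to the mean, and the second claim follows.
\end{proof}

\end{document}
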